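\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{microtype}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{qn}{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\WR}{\mathrm{WReach}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Fat minors can be thinned (almost everywhere)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fat minors are a large scale version of graph minors. Georgakopoulos and Papasoglu conjectured that every graph with no $K$-fat $H$-minor is quasi-isometric to a graph with no $H$-minor. This is now known to be false, even if the second graph is only required to exclude some larger minor.

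In this paper, we prove that an approximate form of the conjecture holds for every graph $H$. If an $n$-vertex graph has no $K$-fat $H$-minor, then all but $\delta n$ of its vertices embed in a weighted $H$-minor free graph with multiplicative distortion $1+\eps$ and additive error $K\delta^{-1}(\eps^{-1}\log n)^{O(1)}$. If $H$ has minimum degree at least 2, we deduce that the whole graph embeds in a random $H$-minor free graph with expected distortion $1+\eps$ and polylogarithmic additive error, and also with expected distortion $O(\log\log n)$ and additive error $O(K)$. In particular, the coarse versions of Kuratowski's theorem, of its extension to any fixed surface, and of the grid theorem all hold in this approximate sense.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Fat minors}

Graphs are finite, and unweighted unless stated otherwise. A \emph{weighted graph} has positive real edge lengths. In both cases $d_G$ denotes the shortest path metric of $G$.

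Let $K\ge 1$ be an integer. A \emph{$K$-fat model} of a graph $H$ in a graph $G$ is a family of non-empty connected sets $T_o\subseteq V(G)$, indexed by $o\in V(H)\cup E(H)$, such that
\begin{itemize}
\item $T_v$ meets $T_e$ whenever the vertex $v$ is an end of the edge $e$, and
\item any other two sets of the family are at distance at least $K$ in $G$.
\end{itemize}
If such a model exists, $H$ is a \emph{$K$-fat minor} of $G$. Bonamy, Bousquet, Esperet, Groenland, Pirot and Scott~\cite{BBEGPS} used this notion to prove that surfaces have asymptotic dimension 2, and suggested that excluding a fat minor should have the same effect on the asymptotic dimension as excluding a minor. It also covers induced minors, since a graph with no induced $H$-minor has no 2-fat $H$-minor.

\subsection{The fat minor conjecture}

Georgakopoulos and Papasoglu~\cite{GP} proposed a much stronger statement: every graph with no $K$-fat $H$-minor is quasi-isometric to an $H$-minor free graph, with constants depending only on $H$ and $K$. This would transfer the metric theory of minor-closed classes to fat minors.

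The conjecture holds for some special graphs $H$, such as $K_3$~\cite{Man,GP}, $K_4$~\cite{AJKW}, $K_{2,t}$~\cite{ADG1} and disjoint unions of cycles~\cite{ABBD}. It was disproved by Davies, Hickingbotham, Illingworth and McCarty~\cite{DHIM}, using a construction of Nguyen, Scott and Seymour~\cite{NSS} (see~\cite{ADG2} for smaller counterexamples). Albrechtsen and Davies~\cite{AD} showed that it fails when $H$ is a grid, and that it remains false if the target graph is allowed to exclude a different minor.

Some consequences of the conjecture have since been proved directly. Graphs excluding a fat minor have balanced separators covered by few balls~\cite{BLPP}, and satisfy a metric form of uniform quasi-wideness~\cite{FLMPP}. They also have bounded Assouad-Nagata dimension, as shown in~\cite{HIMW} for planar $H$ and in~\cite{Wal} for all $H$. To our knowledge, for general $H$ nothing was known about approximating their metric by that of an $H$-minor free graph, beyond what holds for all graphs.

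\subsection{Almost all vertices}

Our main result is that the failure of the conjecture can be confined to polylogarithmic scales and to a small proportion of the vertices. In the statements below, $G$ is a connected graph on $n\ge 4$ vertices, $\eps,\delta\in(0,1]$, and $\log$ is the binary logarithm. The constant $c$ is absolute (our proofs give $c=73$), and $C_H$ depends only on $H$.

\begin{thm}\label{thm:main}
Suppose that $G$ has no $K$-fat $H$-minor, and let $A=C_HK\delta^{-1}(\eps^{-1}\log n)^c$. There is a random triple $(F,\phi,X)$, where $F$ is a weighted $H$-minor free graph, $\phi:V(G)\to V(F)$ and $X\subseteq V(G)$, such that
\begin{enumerate}[(i)]
\item $\Prob(x\in X)\ge 1-\delta$ for every $x\in V(G)$,
\item $d_F(\phi(x),\phi(y))\ge d_G(x,y)-A$ for all $x,y\in V(G)$, and
\item $d_F(\phi(x),\phi(y))\le (1+\eps)\,d_G(x,y)+A$ for all $x,y\in X$.
\end{enumerate}
Moreover, the underlying graph of $F$ is always a $K$-fat minor of $G$.
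\end{thm}

Properties (ii) and (iii) hold for every outcome. By (i), some outcome has $|X|\ge(1-\delta)n$, and the same is true with any measure on $V(G)$ in place of the counting measure.

Theorem~\ref{thm:main} is weaker than the conjecture in that $A$ depends on $n$, some vertices are lost, and we obtain an embedding in a weighted graph rather than a quasi-isometry onto a graph. On the other hand it holds for every $H$, the excluded minor does not change, and the multiplicative distortion is arbitrarily close to 1. At the price of a larger additive error, no vertex needs to be lost.

\begin{corollary}\label{cor:all}
If $G$ has no $K$-fat $H$-minor, then there are a weighted $H$-minor free graph $F$ and a map $\phi:V(G)\to V(F)$ satisfying (ii) and (iii) with $X=V(G)$ and $A=C_H\sqrt{Kn}\,(\eps^{-1}\log n)^c$.
\end{corollary}

\subsection{Random embeddings}

A weighted graph $F$ \emph{dominates} $G$ if $V(G)\subseteq V(F)$ and $d_F\ge d_G$ on $V(G)$. Fakcharoenphol, Rao and Talwar~\cite{FRT} proved that every graph is dominated by a random tree in which distances are stretched by $O(\log n)$ in expectation. For general graphs this cannot be improved by replacing trees with another proper minor-closed class~\cite{CG}.

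We show that excluding a fat minor changes the picture. An \emph{extended $K$-fat minor} of $G$ is a weighted graph obtained from a $K$-fat minor of $G$ by repeatedly adding leaves. If $G$ has no $K$-fat $H$-minor and $H$ has minimum degree at least 2, then all these graphs are $H$-minor free (see Observation~\ref{obs:minor}).

\begin{thm}\label{thm:random}
If $G$ has no $K$-fat $H$-minor, then $G$ is dominated by a random extended $K$-fat minor $F$ such that for all $x,y\in V(G)$,
\[
\E\, d_F(x,y)\le (1+\eps)\,d_G(x,y)+C_HK(\eps^{-1}\log n)^c .
\]
\end{thm}

Using the bound on the Assouad-Nagata dimension from~\cite{Wal}, we can make the additive error independent of $n$. The distortion is then exponentially smaller than for general graphs.

\begin{thm}\label{thm:loglog}
If $G$ has no $K$-fat $H$-minor, then $G$ is dominated by a random extended $K$-fat minor $F$ such that for all $x,y\in V(G)$,
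\[
\E\, d_F(x,y)\le C_H(\log\log n)\, d_G(x,y)+C_HK .
\]
\end{thm}

\subsection{Surfaces, treewidth and geodesic spaces}

Since the target graph comes from a fat minor of $G$, our theorems respect any number of excluded minors at once. The classes below are minor-closed and closed under adding leaves, so Kuratowski's theorem and the grid theorem~\cite{RS} give the following.

\begin{corollary}\label{cor:classes}
In Theorems~\ref{thm:main}, \ref{thm:random} and~\ref{thm:loglog}, the graph $F$
\begin{itemize}
\item is planar, if $G$ has no $K$-fat $K_5$-minor and no $K$-fat $K_{3,3}$-minor;
\item embeds in a surface $\Sigma$, if no forbidden minor for $\Sigma$ is a $K$-fat minor of $G$;
\item has treewidth bounded by a function of $H$, if $H$ is planar.
\end{itemize}
\end{corollary}

Results on minor-closed classes that are stable under averaging can now be carried over to fat minors. As an example, weighted graphs of bounded treewidth embed in $L_1$ with bounded distortion~\cite{L1}, and this has the following consequence.

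\begin{corollary}\label{cor:l1}
If $H$ is planar and $G$ has no $K$-fat $H$-minor, then $G$ embeds in $L_1$ with distortion at most $C_H(K+\log\log n)$.
\end{corollary}

Fat minors of a geodesic space, for instance a closed Riemannian manifold, are defined as for graphs, using path-connected sets. Theorem~\ref{thm:main} extends to this setting.

\begin{corollary}\label{cor:geodesic}
Let $Z$ be a geodesic space with no $K$-fat $H$-minor which is covered by $n$ balls of radius $\eps K$. Then there are a random weighted $H$-minor free graph $F$, a random map $\phi:Z\to V(F)$ and a random set $X\subseteq Z$ satisfying (i)--(iii) of Theorem~\ref{thm:main}, with $Z$ in place of $G$ and $1+5\eps$ in place of $1+\eps$.
\end{corollary}

\subsection{Outline of the paper}

As in~\cite{ADG1}, we look for an approximation of $G$ whose minors are fat minors of $G$. In Section~\ref{sec:partition} we show that the random partition of Miller, Peng and Xu~\cite{MPX} gives a fat minor, once we ignore the places where three parts nearly meet. These places are rare, but a long geodesic can still be expected to hit one. The rest of the proof removes this obstacle.

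In Section~\ref{sec:hubs} we apply results on minor free graphs to these random fat minors. We deduce that any two vertices are joined by an almost shortest route made of two kinds of steps: \emph{links}, of which there are few near any vertex, and \emph{jumps}, of which each vertex needs few.

In Section~\ref{sec:links} we use the local lemma to preserve all the links, and each jump with high probability. We then choose edge weights under which the links keep almost exactly their length. This proves Theorem~\ref{thm:main}.

Theorems~\ref{thm:random} and~\ref{thm:loglog} are proved in Section~\ref{sec:random}, and the remaining corollaries in Section~\ref{sec:cor}. Section~\ref{sec:ccl} contains some open problems.

\section{Random partitions and fat minors}\label{sec:partition}

\subsection{Terminology}

We write $d=d_G$ and set
\[
\Lambda:=\lceil 100\ln n\rceil .
\]
Balls and diameters are taken with respect to $d$. The length of a path $P$ is denoted by $|P|$, and its subpath between $p$ and $q$ by $P[p,q]$.

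\begin{obs}\label{obs:minor}
Every minor of a $K$-fat minor of $G$ is a $K$-fat minor of $G$.
\end{obs}

\begin{proof}
To delete a vertex or an edge, discard the corresponding sets of the model. To contract an edge $uv$, use $T_u\cup T_{uv}\cup T_v$ for the new vertex, and keep one edge from each parallel pair.
\end{proof}

\subsection{Shifts and bad vertices}

Fix a real $b$ with $K\le b\le n$, and let $D:=\Lambda b$. Let $(\xi_u)_{u\in V(G)}$ be independent exponential variables of mean $b$, and let $s_u:=\min(\xi_u,D)$. We call $(s_u)$ the \emph{shifts with parameter $b$}. The \emph{score} of $u$ at a vertex $x$, and the top score at $x$, are
\[
\sigma_u(x):=s_u-d(u,x)\qquad\text{and}\qquad \sigma(x):=\max_{u\in V(G)}\sigma_u(x).
\]
These functions of $x$ are 1-Lipschitz, and $\sigma(x)\ge s_x\ge 0$.

Let $\nu(x,r)$ be the number of vertices $u$ with $\sigma_u(x)\ge\sigma(x)-r$. A vertex $x$ is \emph{crowded} if $\nu(x,3b)>\Lambda$, and \emph{bad} if it is crowded or $\nu(x,7K)\ge 3$. A path or an edge is \emph{good} if it has no bad vertex.

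\begin{lemma}\label{lem:prob}
Each vertex is crowded with probability at most $n^{-4}$. If $\ell\ge K$ and $P$ is a path of length at most $\ell$, then
\[
\Prob(P\text{ is not good})\le 200\,\ell K/b^2,
\]
and this event is determined by the shifts of the vertices at distance at most $2D$ from $P$.
\end{lemma}

\begin{proof}
The families $(s_u)$ and $(\xi_u)$ differ with probability at most $ne^{-\Lambda}\le n^{-99}$. If the scores are computed from $(\xi_u)$, then for every integer $j\ge1$ we have the standard estimate (see~\cite{MPVX})
\begin{equation}\label{eq:tail}
\Prob(\nu(x,r)>j)\le (1-e^{-r/b})^j .
\end{equation}
To see this, assume $j<n$. Condition on the set $J$ of the $j$ vertices with highest scores at $x$, and on the scores of all other vertices, the largest of which is $\tau$. The scores of the vertices in $J$ are now independent, each conditioned to exceed $\tau$. By lack of memory, each is at most $\tau+r$ with probability at most $1-e^{-r/b}$. This must happen for all of them if $\nu(x,r)>j$.

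It follows that $x$ is crowded with probability at most $(1-e^{-3})^\Lambda+n^{-99}\le n^{-4}$. Choose at most $2\ell/K$ vertices of $P$ such that every vertex of $P$ is within distance $K$ of one of them. If $\nu(y,7K)\ge3$ and $d(x,y)\le K$, then $\nu(x,9K)\ge 3$. By~\eqref{eq:tail} with $j=2$, the probability that $P$ is not good is at most
\[
\frac{2\ell}{K}\Big(\frac{9K}{b}\Big)^2+n^{-99}+n^{-3}\le \frac{200\,\ell K}{b^2},
\]
where we used $b\le n$. Finally, if $d(u,x)>2D$ then $\sigma_u(x)<-D\le\sigma(x)-7b$, so $s_u$ has no influence on whether $x$ is bad.
\end{proof}

\subsection{Cells}

Order the vertices by non-increasing shift. Going through them in this order, we build a set $U$ of \emph{centres}: we add $u$ to $U$ unless some $v$ already in $U$ has $\sigma_v(u)>s_u-K$. We will use three properties.
\begin{enumerate}[(P1)]
\item For every vertex $x$, we have $\max_{u\in U}\sigma_u(x)>\sigma(x)-K$. Indeed, if $u$ was rejected because of $v$, then $\sigma_v(x)\ge\sigma_v(u)-d(u,x)>\sigma_u(x)-K$.
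\item For distinct $u,v\in U$, we have $\sigma_u(u)-\sigma_v(u)\ge K$. If $v$ precedes $u$, this is the rule above. Otherwise $s_u-s_v+d(u,v)\ge s_v-s_u+d(u,v)\ge K$.
\item The function $\sigma_u-\sigma_v$ is 2-Lipschitz, and does not decrease along a geodesic directed towards $u$.
\end{enumerate}

Let $\phi(x)$ be the first centre $u$ maximising $\sigma_u(x)$. The \emph{cell} of $u\in U$ is $C_u:=\phi^{-1}(u)$, which contains $u$ by (P2). The \emph{cell graph} $F$ has vertex set $U$, and distinct centres $u,v$ are adjacent in $F$ if some good edge of $G$ joins $C_u$ to $C_v$.

\begin{lemma}\label{lem:cells}
The following hold.
\begin{enumerate}[(a)]
\item Every geodesic from a vertex of $C_u$ to $u$ lies in $C_u$ and has length at most $2D$.
\item If $x$ is not crowded, then the ball of radius $b$ around $x$ meets at most $\Lambda$ cells.
\item If $\ell\ge b$ and $P$ is a good path of length at most $\ell$, then $\phi(V(P))$ is a connected set of at most $2\Lambda\ell/b$ vertices of $F$.
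\end{enumerate}
\end{lemma}

\begin{proof}
The geodesic in (a) stays in $C_u$ by (P3). For $x\in C_u$, (P1) gives $\sigma_u(x)>-K$, so $d(u,x)<D+K\le 2D$. For (b), if $y\in C_u$ and $d(x,y)\le b$, then
\[
\sigma_u(x)\ge\sigma_u(y)-b>\sigma(y)-K-b\ge\sigma(x)-3b .
\]
For (c), the set is connected by the definition of $F$. The path $P$ is covered by at most $2\ell/b$ balls of radius $b$ centred on $P$, and (b) applies to each of them.
\end{proof}

\begin{lemma}\label{lem:fat}
For every value of the shifts, the cell graph $F$ is a $K$-fat minor of $G$.
\end{lemma}

\begin{proof}
We view each $o\in V(F)\cup E(F)$ as a subset of $U$ of size 1 or 2. We will find connected sets $T_o$, with the required intersections, such that
\begin{equation}\label{eq:lead}
\sigma_p-\sigma_q\ge K\ \text{ on }T_o,\qquad\text{for all }p\in o\text{ and }q\in U\setminus o .
\end{equation}
This suffices. If $o$ and $o'$ are distinct and not incident, there are $p\in o\setminus o'$ and $q\in o'\setminus o$. The 2-Lipschitz function $\sigma_p-\sigma_q$ is at least $K$ on $T_o$ and at most $-K$ on $T_{o'}$, so $d(T_o,T_{o'})\ge K$.

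For $u\in U$, let $T_u$ be the set of all vertices at which $\sigma_u-\sigma_q\ge K$ for every $q\in U\setminus\{u\}$. These sets are pairwise disjoint. By (P2) and (P3), $T_u$ contains $u$ and is connected.

Let $uv\in E(F)$, and take $x\in C_u$ which is not bad and has a neighbour in $C_v$. By (P1), $\sigma_u(x)>\sigma(x)-K$, and hence $\sigma_v(x)\ge\sigma_u(x)-2>\sigma(x)-3K$. As $x$ is not bad, every $q\in U\setminus\{u,v\}$ has $\sigma_q(x)<\sigma(x)-7K$. So both $\sigma_u(x)$ and $\sigma_v(x)$ exceed $\sigma_q(x)+4K$. Take geodesics from $x$ to $u$ and from $x$ to $v$. By (P3), on their union we have
\begin{equation}\label{eq:max}
\max(\sigma_u,\sigma_v)>\sigma_q+4K\qquad\text{for all }q\in U\setminus\{u,v\}.
\end{equation}
This union contains a path from $T_u$ to $T_v$ with no internal vertex in $T_u\cup T_v$. Let $T_{uv}$ be its vertex set.

By~\eqref{eq:max}, a vertex of $T_{uv}$ lies in $T_u$ if and only if $\sigma_u-\sigma_v\ge K$ at that vertex. Only the first vertex of the path does so, and thus $\sigma_u-\sigma_v<K+2\le 3K$ on $T_{uv}$. Symmetrically, $\sigma_v-\sigma_u<3K$ on $T_{uv}$. Together with~\eqref{eq:max}, this proves~\eqref{eq:lead} for $o=uv$.
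\end{proof}

\section{Hubs, links and jumps}\label{sec:hubs}

In this section $G$ has no $K$-fat $H$-minor. By Observation~\ref{obs:minor} and Lemma~\ref{lem:fat}, all its cell graphs are $H$-minor free.

\subsection{Weak reachability}

We use the following theorem of Abraham and Gavoille.

\begin{thm}[\cite{AG}]\label{thm:ag}
There is an integer $k=k(H)\ge1$ such that every connected $H$-minor free graph $J$ has vertex sets $S_1,\dots,S_t$ with the following properties. Each $S_i$ is the union of $k_i$ shortest paths of $J-(S_1\cup\dots\cup S_{i-1})$, where $\sum_i k_i\le k$, and each component of $J-(S_1\cup\dots\cup S_t)$ has at most $|V(J)|/2$ vertices.
\end{thm}

Given a linear order on the vertices of a graph, let $\WR_\ell(u)$ be the set of vertices $z$ for which there is a path of length at most $\ell$ from $u$ to $z$ whose smallest vertex is $z$ (see~\cite{KY}). The next lemma is a standard consequence of Theorem~\ref{thm:ag}.

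\begin{lemma}\label{lem:wcol}
Every $H$-minor free graph $J$ on at most $n$ vertices has a linear order such that $|\WR_\ell(u)|\le 3k\Lambda\ell$ for every vertex $u$ and every real $\ell\ge1$.
\end{lemma}

\begin{proof}
We may assume that $J$ is connected. Put the vertices of $S_1,\dots,S_t$ first, in this order, and then order the remaining components recursively. If $z\in S_i\cap\WR_\ell(u)$, then $z$ is within distance $\ell$ of $u$ in $J-(S_1\cup\dots\cup S_{i-1})$. A shortest path of this graph contains at most $2\ell+1\le3\ell$ such vertices. If $z\in\WR_\ell(u)$ lies in no $S_i$, then the path witnessing this stays in one component of $J-\bigcup_iS_i$. The recursion has depth at most $\log n+1\le\Lambda$, and the bound follows.
\end{proof}

\subsection{Hubs}

We now find a sparse system of hubs through which all distances of a given scale can be routed, in the spirit of the distance labellings of~\cite{Tho,AG}. Let $m:=48k\Lambda^5/\eps$.

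\begin{lemma}\label{lem:hubs}
Let $25600K\Lambda^2/\eps^2\le L\le 2n$. There is a family $\mathcal{Y}_L$ of pairs $(z,Y)$, with $z\in Y\subseteq V(G)$, such that
\begin{enumerate}[(a)]
\item whenever $d(x,y)\le L$, some $(z,Y)\in\mathcal{Y}_L$ has $x,y\in Y$ and
\[
d_{G[Y]}(x,z)+d_{G[Y]}(z,y)\le d(x,y)+\eps L/2;
\]
\item every ball of radius $\eps L/(8\Lambda)$ meets $Y$ for at most $m$ pairs $(z,Y)\in\mathcal{Y}_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b:=\eps L/(8\Lambda)$, so that $K\le b\le n$ and $2D=\eps L/4$. Fix a geodesic between any two vertices at distance at most $L$. By Lemma~\ref{lem:prob}, for shifts with parameter $b$, each of these geodesics fails to be good with probability at most $200LK/b^2\le1/2$.

Take $\Lambda$ independent samples of the shifts. The hypothesis on $L$ gives $\Lambda\le n$, so $n^22^{-\Lambda}+\Lambda n^{-3}<1$. We can therefore fix the samples so that each chosen geodesic is good in some sample, and no vertex is crowded in any sample.

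For each sample, order the cell graph as in Lemma~\ref{lem:wcol}. Let $\ell:=2\Lambda L/b=16\Lambda^2/\eps$. For each centre $z$, put in $\mathcal{Y}_L$ the pair $(z,Y_z)$, where $Y_z$ is the union of the cells $C_u$ with $z\in\WR_\ell(u)$. A ball of radius $b$ meets at most $\Lambda$ cells in each of the $\Lambda$ samples, and each cell is used by at most $3k\Lambda\ell$ sets $Y_z$. This proves (b).

For (a), consider a sample in which the geodesic $P$ between $x$ and $y$ is good. By Lemma~\ref{lem:cells}(c), $\phi(V(P))$ is a connected set of at most $\ell$ vertices of the cell graph. Its smallest element $z$ thus lies in $\WR_\ell(u)$ for all $u\in\phi(V(P))$, so $Y_z$ contains both $V(P)$ and $C_z$. By Lemma~\ref{lem:cells}(a), there is a path of length at most $\eps L/4$ from $P$ to $z$ in $G[C_z]$, and (a) follows.
\end{proof}

\subsection{Links and jumps}

Only few hubs are relevant near any vertex, but a small ball may still meet a very large number of routes leading to the same hub. We will merge nearby routes, always moving the lighter one onto the heavier one as in heavy path decompositions~\cite{ST}.

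Let $R$ and $M$ be positive integers. An \emph{$(R,M)$-system} is a finite family of ordered pairs $(p,q)$ of vertices, called \emph{links}, such that $d(p,q)\le R$ for each link, and every ball of radius $10R$ contains the first vertex of at most $M$ links. It is important that the value of $M$ in the next lemma does not depend on $R$.

\begin{lemma}\label{lem:jumps}
Let $M:=\lceil 34000k\Lambda^7/\eps^2\rceil$, and let $R$ be an integer with $160K\Lambda/\eps\le R\le \eps n/(160\Lambda)$. There is an $(R,M)$-system, and for each vertex $x$ a set $\mathcal{J}(x)$ of at most $M$ pairs of vertices at distance at most $20R$, called \emph{jumps}, with the following property. Any two vertices $x,y$ are joined by a chain of links and of at most $2\Lambda$ jumps from $\mathcal{J}(x)\cup\mathcal{J}(y)$, each traversed in either direction, whose links satisfy
\[
\sum_{(p,q)}\big(d(p,q)+\eps R\big)\le(1+3\eps)\,d(x,y)+200\Lambda R .
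\]
\end{lemma}

\begin{proof}
Let $L_0:=160\Lambda R/\eps\le n$. A \emph{scale} is a number $L=2^jL_0\le2n$, where $j\ge0$ is an integer. There are at most $\Lambda$ scales, and Lemma~\ref{lem:hubs} applies to each of them. Let $W:=\lceil32\Lambda/\eps\rceil$.

Fix a scale $L$ and a pair $(z,Y)\in\mathcal{Y}_L$. Give length 1 to the edges of $G[Y]$ and length $W$ to all other edges, and let $t(v)$ be the resulting distance from $v$ to $z$. Then $t$ is $W$-Lipschitz with respect to $d$. Call $v$ a \emph{client} of $(z,Y)$ if $t(v)\le2L$. Each client is within distance $2L/W\le\eps L/(16\Lambda)$ of $Y$, and $10R\le\eps L/(16\Lambda)$. By Lemma~\ref{lem:hubs}(b), a ball of radius $10R$ contains clients of at most $\Lambda m$ pairs, over all scales.

The $i$th \emph{band} of $(z,Y)$ is the set of clients $v$ with $(i-1)R<t(v)\le iR$, so the 0th band is $\{z\}$. Place a token on every client. We process the bands $i\ge1$ in decreasing order, as follows.
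\begin{itemize}
\item While the band has an unselected vertex carrying a token, select such a vertex $p$ carrying the largest number of tokens. Move to $p$ all tokens lying on unselected vertices of the band within distance $20R$ of $p$. These moves are the jumps.
\item Then, for each selected vertex $p$, follow a shortest path from $p$ to $z$ for the modified lengths, up to its first vertex $q$ in a lower band. Make $(p,q)$ a link, and move all tokens from $p$ to $q$.
\end{itemize}
Each edge of the path in the second step decreases $t$ by at least 1, so
\[
d(p,q)\le\min\big(R,\,t(p)-t(q)\big).
\]
All tokens end at $z$. Tokens on the same vertex are never separated, and a jump at least doubles the size of the pile containing the jumping token. So each token makes at most $\log n\le\Lambda$ jumps.

Do this for all scales and all pairs, and let $\mathcal{J}(x)$ consist of the jumps made by the tokens starting at $x$. Then $|\mathcal{J}(x)|\le\Lambda^2m\le M$. Selected vertices of the same band are more than $20R$ apart, and a ball of radius $10R$ meets at most $21W$ bands of a given pair. Such a ball therefore contains the first vertex of at most $21W\Lambda m\le M$ links.

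Consider the token starting at a client $x$ of $(z,Y)$. It uses at most $\lceil t(x)/R\rceil$ links. Each of its jumps increases $t$ by less than $R$, so the sum of $d(p,q)$ over its links is at most $t(x)+\Lambda R$. The sum of $d(p,q)+\eps R$ over these links is thus at most $(1+\eps)t(x)+(\Lambda+1)R$.

Finally, given $x$ and $y$, let $L$ be the smallest scale with $d(x,y)\le L$, so that $L\le\max(L_0,2d(x,y))$. For the pair given by Lemma~\ref{lem:hubs}(a), both $x$ and $y$ are clients, and
\[
t(x)+t(y)\le d(x,y)+\eps L/2\le(1+\eps)\,d(x,y)+80\Lambda R .
\]
The trajectories of their two tokens together form the required chain.
\end{proof}

\section{Preserving the links}\label{sec:links}

In this section we prove the following result, in which $G$ is not assumed to exclude a fat minor.

\begin{thm}\label{thm:links}
Consider an $(R,M)$-system in $G$. Let $\Gamma:=6000M^4\Lambda^3/\eps^2$, and suppose that $16000\,\Gamma^2MK/\delta\le R\le n$. There are a random weighted $K$-fat minor $F$ of $G$ and a random map $\phi:V(G)\to V(F)$ such that
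\begin{enumerate}[(a)]
\item $d_F(\phi(x),\phi(y))\ge d(x,y)-R$ for all vertices $x,y$;
\item $d_F(\phi(p),\phi(q))\le d(p,q)+\eps R$ for all links $(p,q)$;
\item if $d(p,q)\le20R$, then $d_F(\phi(p),\phi(q))\le480\Lambda^2R$ with probability at least $1-\delta/M$.
\end{enumerate}
\end{thm}

\subsection{Tracks}

We first replace the links by paths, in such a way that nearby paths coincide most of the time. Colour the links greedily with colours $1,\dots,M$, so that links whose first vertices are within distance $10R$ receive distinct colours.

Let $\eta:=\eps/(2M)$. Choose weights $\omega_1(e)\in(1,1+\eta)$ for the edges of $G$ which, together with 1, are linearly independent over $\mathbb{Q}(\eta)$. For $i=1,\dots,M$ in turn, define the \emph{track} of each link $(p,q)$ of colour $i$ as the $\omega_i$-shortest path from $p$ to $q$, directed from $p$ to $q$. Then obtain $\omega_{i+1}$ from $\omega_i$ by adding $\eta$ to the weight of each edge that lies on no track defined so far. Shortest paths are unique at every stage, by the choice of $\omega_1$. Tracks inherit the colours of their links, and tracks of distinct links are regarded as distinct.

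For $i\le M$, all weights $\omega_i(e)$ lie in $[1,1+\eps/2]$. The weight of a track does not change after it is defined, while other weights do not decrease, so a track remains a shortest path at all later stages. This gives the following properties.
\begin{enumerate}[(T1)]
\item If $x,y$ lie on a track $P$, then $|P[x,y]|\le(1+\eps/2)\,d(x,y)$. In particular $|P|\le2R$.
\item At most $M$ tracks lie within distance $6R$ of a given track, including itself. Distinct tracks of the same colour are more than $6R$ apart.
\item The intersection of two tracks is empty or a subpath of both.
\end{enumerate}

The \emph{owner} of a vertex lying on some track is the track of smallest colour containing it. Fix a real $w$ with $1\le w\le R$. A vertex on a track is \emph{exposed} if it is within distance $w$ of a track whose colour is smaller than that of its owner.

\begin{lemma}\label{lem:exposed}
The exposed vertices of any track are covered by at most $M^3$ of its subpaths, each of length at most $8w/\eta$.
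\end{lemma}

\begin{proof}
Let $P$ be a track of colour $i$. By (T2) and (T3), the vertices owned by $P$ form at most $M$ subpaths of $P$. Let $S$ be one of them, and let $Q$ be a track of colour $j<i$. Suppose that $x,y\in V(S)$ are within distance $w$ of vertices $x',y'$ of $Q$, respectively. As $P$ is $\omega_i$-shortest and $Q$ is $\omega_j$-shortest,
\[
\omega_i(P[x,y])\le 4w+\omega_i(Q[x',y'])=4w+\omega_j(Q[x',y'])\le 8w+\omega_j(P[x,y]).
\]
No edge of $S$ lies on a track of colour less than $i$, so $\omega_i\ge\omega_j+\eta$ on these edges. It follows that $|P[x,y]|\le8w/\eta$. There are at most $M$ choices for $S$, and at most $M$ tracks $Q$ within distance $w$ of $P$. So the exposed vertices owned by $P$ are covered by at most $M^2$ subpaths of $P$ of length at most $8w/\eta$.

Now let $P'$ be any track. Its vertices have at most $M$ different owners. By (T3), each of the subpaths found for these owners either misses $P'$ or meets it in a subpath of $P'$.
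\end{proof}

\subsection{Choosing the shifts and the weights}

We use the Lov\'asz local lemma together with the usual bound on the conditional distribution.

\begin{thm}[see Theorem 1.1 in~\cite{HSS}]\label{thm:lll}
Consider finitely many independent random variables, and a finite family $\mathcal{E}$ of events, each determined by a specified set of these variables. Let $0<\alpha<1$. Suppose that each event of $\mathcal{E}$ shares variables with at most $M$ others and has probability at most $\alpha(1-\alpha)^M$. Then the event $\Omega$ that no event of $\mathcal{E}$ occurs has positive probability. Moreover, if an event $B$ determined by the variables shares variables with at most $j$ events of $\mathcal{E}$, then $\Prob(B\mid\Omega)\le(1-\alpha)^{-j}\,\Prob(B)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Take shifts with parameter $b:=R/\Gamma$, and note that $K\le b\le n$. Let $w:=4D=4\Lambda b$, so that $1\le w\le R/2$. By Lemma~\ref{lem:cells}(a), every cell has diameter at most $w$. By Lemma~\ref{lem:prob}, a path of length at most $20R$ fails to be good with probability at most
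\[
\frac{4000RK}{b^2}=\frac{4000\,\Gamma^2K}{R}\le\frac{\delta}{4M},
\]
and these events share no variables for two paths at distance more than $w$.

Apply Theorem~\ref{thm:lll} to the events that the tracks are not good, with $\alpha=1/(2M)$. The hypotheses hold by (T2), since $(1-\alpha)^M\ge1/2$. From now on, we condition on the event that all tracks are good.

Let $F$ be the cell graph and let $\phi$ be as in Section~\ref{sec:partition}. By Lemma~\ref{lem:fat}, $F$ is a $K$-fat minor of $G$. We choose an \emph{anchor} $a(u)\in C_u$ for each centre $u$. If $C_u$ meets no track, let $a(u):=u$. Otherwise, let $Q_u$ be the track of smallest colour meeting $C_u$, which is unique by (T2), and let $a(u)$ be the last vertex of $Q_u$ in $C_u$. Give each edge $uv$ of $F$ the weight $d(a(u),a(v))$. By the triangle inequality,
\[
d_F(\phi(x),\phi(y))\ge d\big(a(\phi(x)),a(\phi(y))\big)\ge d(x,y)-2w,
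\]
which proves (a).

Each edge of $F$ has weight at most $2w+1\le3w$. So by Lemma~\ref{lem:cells}(c), if $x$ and $y$ are joined by a good path of length at most $\ell$, where $\ell\ge b$, then
\begin{equation}\label{eq:crude}
d_F(\phi(x),\phi(y))\le 3w\cdot2\Lambda\ell/b=24\Lambda^2\ell .
\end{equation}
A geodesic of length at most $20R$ is covered by two balls of radius $5R$. If a track is within distance $w$ of this geodesic, then its first vertex is within distance $8R$ of the centre of one of these balls. There are thus at most $2M$ such tracks. By Theorem~\ref{thm:lll}, the conditional probability that the geodesic is not good is at most $(1-\alpha)^{-2M}\delta/(4M)\le\delta/M$. Together with~\eqref{eq:crude}, this proves (c).

It remains to prove (b). We claim that if $S$ is a subpath of a track, with ends $x,y$ and no exposed vertex, then
\begin{equation}\label{eq:fine}
d_F(\phi(x),\phi(y))\le|S|+50\Lambda^2w .
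\end{equation}
As no vertex of $S$ is exposed, consecutive vertices of $S$ have owners of the same colour, and hence the same owner by (T2). So all vertices of $S$ have the same owner $Q$, and $S$ is a subpath of $Q$ by (T3). Since cells have diameter at most $w$, we also have $Q_u=Q$ for every cell $C_u$ meeting $S$.

Assume that $y$ does not precede $x$ on $Q$. Let $x_1:=x$, and given $x_i\in V(S)$, let $u_i:=\phi(x_i)$. Then $a(u_i)$ is equal to $x_i$ or comes after it on $Q$. If $a(u_i)$ comes strictly before $y$, let $x_{i+1}\in V(S)$ be its successor on $Q$. In this case $a(u_i)x_{i+1}$ is a good edge leaving $C_{u_i}$, so $u_iu_{i+1}\in E(F)$. The process stops at an index $j$ for which $y$ lies on $Q[x_j,a(u_j)]$. Both ends of this path are in $C_{u_j}$, so it has length at most $2w$ by (T1). The anchors $a(u_1),\dots,a(u_j)$ appear in this order on $Q$, and therefore
\[
d_F(u_1,u_j)\le|Q[x,a(u_j)]|\le|S|+2w .
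\]
By~\eqref{eq:crude} we have $d_F(u_j,\phi(y))\le48\Lambda^2w$, and~\eqref{eq:fine} follows.

Let $P$ be the track of a link $(p,q)$. Extend the subpaths given by Lemma~\ref{lem:exposed} by one edge at each end where possible, and remove overlaps. This expresses $P$ as a concatenation of at most $M^3$ paths of length at most $10w/\eta$, and at most $M^3+1$ paths with no exposed vertex. Applying~\eqref{eq:crude} to the former and~\eqref{eq:fine} to the latter,
\[
d_F(\phi(p),\phi(q))\le|P|+\frac{340M^3\Lambda^2w}{\eta}=|P|+\frac{2720M^4\Lambda^3R}{\eps\Gamma}\le|P|+\frac{\eps R}2 .
\]
By (T1), $|P|\le d(p,q)+\eps R/2$. This proves (b).
\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is enough to prove the theorem with $1+3\eps$ in place of $1+\eps$. Take $M$ as in Lemma~\ref{lem:jumps} and $\Gamma$ as in Theorem~\ref{thm:links}, and set
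\[
R:=\lceil16000\,\Gamma^2MK/\delta\rceil,\qquad A:=1200\Lambda^3R/\eps=O\big(k^9K\delta^{-1}\eps^{-23}\Lambda^{72}\big).
\]
If $A\ge n$, we can take for $F$ a single vertex and let $X=V(G)$. Otherwise, Lemma~\ref{lem:jumps} applies, and Theorem~\ref{thm:links} applies to the resulting $(R,M)$-system. This gives $F$ and $\phi$ satisfying (ii), and $F$ is $H$-minor free by Observation~\ref{obs:minor}.

Let $X$ be the set of vertices $x$ such that $d_F(\phi(p),\phi(q))\le480\Lambda^2R$ for every jump $(p,q)\in\mathcal{J}(x)$. As $|\mathcal{J}(x)|\le M$, property (i) follows from Theorem~\ref{thm:links}(c). For $x,y\in X$, we sum along the chain of Lemma~\ref{lem:jumps} and use Theorem~\ref{thm:links}(b) to obtain
\[
d_F(\phi(x),\phi(y))\le(1+3\eps)\,d(x,y)+200\Lambda R+2\Lambda\cdot480\Lambda^2R\le(1+3\eps)\,d(x,y)+A .\qedhere
\]
\end{proof}

\section{Random embeddings}\label{sec:random}

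\subsection{Attaching the lost vertices}

A metric $\rho$ is an \emph{ultrametric} if $\rho(x,z)\le\max(\rho(x,y),\rho(y,z))$ for all $x,y,z$. Every finite ultrametric space is isometric to a set of vertices of a weighted tree. We use such trees to attach the vertices of $G$ to $F$. The idea is similar to the extension of Ramsey embeddings in~\cite{MN} and to the peeling lemma of~\cite{LS}.

\begin{lemma}\label{lem:attach}
Let $(F_0,\phi,X)$ satisfy (ii) and (iii) of Theorem~\ref{thm:main}, and let $\rho\ge d$ be an ultrametric on $V(G)$. By repeatedly adding leaves to $F_0$ we can obtain a weighted graph $F$ dominating $G$ such that
\begin{enumerate}[(a)]
\item $d_F(x,y)\le7\rho(x,y)$ for all $x,y\in V(G)$, and
\item $d_F(x,y)\le(1+\eps)\,d(x,y)+9A$ for all $x,y\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $X$ is empty, replace it by a single vertex. The closed $\rho$-balls of radius $A$ partition $V(G)$. Let $N$ consist of one vertex of $X$ from each of these balls that meets $X$. Fix an order on $N$, and let $\pi(x)$ be the first vertex of $N$ at minimum $\rho$-distance from $x$. For each $z\in N$, take a new weighted tree realising $\rho$ on $\pi^{-1}(z)$, and join its vertex $z$ to the vertex $\phi(z)$ of $F_0$ by an edge of weight $A$. Let $F$ be the resulting graph.

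If $\pi(x)=\pi(y)$, then $d_F(x,y)=\rho(x,y)$, which is at most $A$ when $x,y\in X$. So assume that $\pi(x)\ne\pi(y)$. Then
\begin{equation}\label{eq:attach}
d_F(x,y)=\rho(x,\pi(x))+\rho(y,\pi(y))+2A+d_{F_0}\big(\phi(\pi(x)),\phi(\pi(y))\big),
\end{equation}
which is at least $d(x,y)$ by (ii) and the triangle inequality.

If we had $\rho(x,y)<\rho(x,\pi(x))$, then $\rho(y,z)=\rho(x,z)$ for all $z\in N$, and so $\pi(x)=\pi(y)$. Hence $\rho(x,\pi(x))\le\rho(x,y)$, and similarly for $y$. It follows that $A<\rho(\pi(x),\pi(y))\le\rho(x,y)$. By (iii), the last term of~\eqref{eq:attach} is at most $2\rho(x,y)+A$, and we obtain (a).

If $x,y\in X$, then the first two terms of~\eqref{eq:attach} are each at most $A$, and the last is at most $(1+\eps)(d(x,y)+2A)+A$. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By~\cite{FRT}, there is an absolute constant $C\ge1$ and a random ultrametric $\rho\ge d$ on $V(G)$ with $\E\,\rho(x,y)\le C(\log n)\,d(x,y)$ for all $x,y$. Independently of $\rho$, take the triple given by Theorem~\ref{thm:main} with $\delta:=\eps/(14C\log n)$, and apply Lemma~\ref{lem:attach}. The event $\{x,y\}\not\subseteq X$ has probability at most $2\delta$ and is independent of $\rho$. Hence
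\[
\E\,d_F(x,y)\le(1+\eps)\,d(x,y)+9A+14\delta\,\E\,\rho(x,y)\le(1+2\eps)\,d(x,y)+9A .
\]
It remains to replace $\eps$ by $\eps/2$.
\end{proof}

\subsection{Small scales}

An \emph{$r$-component} of a set of vertices is a maximal subset in which any two vertices are joined by a sequence of vertices of the subset with consecutive distances at most $r$. The next statement is Theorem 1 in~\cite{Wal}, in the form given by the proof of Lemma 4 there. It is only used for Theorem~\ref{thm:loglog}.

\begin{thm}[\cite{Wal}]\label{thm:nagata}
There is an integer $a=a(H)$ with the following property. If $G$ has no $K$-fat $H$-minor and $r\ge K$ is an integer, then $V(G)$ has a partition into sets $V_1,\dots,V_a$ whose $r$-components have diameter at most $ar$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:loglog}]
We first turn Theorem~\ref{thm:nagata} into a random partition, in the usual way. Choose $\tau$ uniformly in $[0,r/4]$. For each vertex $x$, take the smallest $i$ with $d(x,V_i)\le\tau$, and assign $x$ to the unique $r$-component of $V_i$ within distance $\tau$ of $x$. This partitions $V(G)$ into sets of diameter at most $(a+1)r$. If $d(x,y)\le r/2$, then $x$ and $y$ are separated only if $\tau$ lies between $d(x,V_i)$ and $d(y,V_i)$ for some $i$. So any two vertices $x,y$ are separated with probability at most $4a\,d(x,y)/r$.

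Let $r_j:=2^jK$, and let $J\le\log n+1$ be the least non-negative integer with $r_J\ge n$. For $0\le j<J$ let $\mathcal{P}_j$ be such a partition with $r=r_j$, and let $\mathcal{P}_J:=\{V(G)\}$. For $x\ne y$, set $\rho(x,y):=(a+1)r_j$, where $j$ is the smallest index such that none of $\mathcal{P}_j,\dots,\mathcal{P}_J$ separates $x$ from $y$. Then $\rho$ is an ultrametric, $\rho\ge d$, and for $j\ge1$,
\[
\Prob\big(\rho(x,y)=(a+1)r_j\big)\le 8a\,d(x,y)/r_j .
\]

Independently of $\rho$, take the triple given by Theorem~\ref{thm:main} with $\eps=1$ and $\delta=1/\log n$, so that $\log(A/K)=O_H(\log\log n)$. Summing over $j$ gives
\[
\E\,\rho(x,y)=O_H\big(K+(\log n)\,d(x,y)\big)
\]
and
\[
\E\min(\rho(x,y),A)=O_H\big(K+(\log\log n)\,d(x,y)\big).
\]
Indeed, in the second sum each $j\ge1$ with $r_j\le A$ contributes $O_H(d(x,y))$, and the contributions of the larger indices are bounded by a geometric series of sum $O_H(d(x,y))$.

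Let $F$ be given by Lemma~\ref{lem:attach}. If $x,y\in X$, its two bounds together show that $d_F(x,y)\le2d(x,y)+9\min(\rho(x,y),A)$. Hence for all $x,y\in V(G)$,
\[
\E\,d_F(x,y)\le2d(x,y)+9\,\E\min(\rho(x,y),A)+14\delta\,\E\,\rho(x,y),
\]
and the theorem follows.
\end{proof}

\section{Nets, $L_1$-embeddings and geodesic spaces}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
We may assume that $K\le n$, since otherwise $F$ can be a single vertex. Let $r:=\lceil\sqrt{Kn}\rceil$, and let $N$ be a maximal set of vertices at pairwise distance more than $2r$. The balls of radius $r$ around these vertices are disjoint, so $|N|\le\max(1,n/r)$ and thus $K|N|\le\sqrt{Kn}$. By Theorem~\ref{thm:main} with $\delta=1/(2|N|)$, there is an outcome with $N\subseteq X$. Send each vertex of $G$ to the image of a nearest vertex of $N$. This increases the additive error by at most $8r$.
\end{proof}

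\begin{proof}[Proof of Corollary~\ref{cor:l1}]
The random graph $F$ constructed for Theorem~\ref{thm:loglog} takes finitely many values, all of treewidth bounded in terms of $H$. By~\cite{L1}, for each of them there is a map $f_F:V(G)\to L_1$ with $d_F(x,y)\le\|f_F(x)-f_F(y)\|_1\le O_H(1)\,d_F(x,y)$. Take the direct sum of these maps, each multiplied by the probability of $F$. Since distinct vertices of $G$ are at distance at least 1, its distortion is $O_H(K+\log\log n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geodesic}]
Let $G$ be the graph on the centres of the balls, in which two centres are adjacent if they are within distance $(1+2\eps)K$ in $Z$. Cutting geodesics of $Z$ into pieces of length at most $K$, we see that for any two centres,
\[
K\,(d_G(x,y)-1)\le d_Z(x,y)\le(1+2\eps)K\,d_G(x,y).
\]
Suppose that $G$ has a 5-fat model of $H$. Sets of the model that are required to be far apart are at distance at least $4K$ in $Z$. Replacing the edges inside each set by geodesics makes it path-connected, and only adds points within distance $3K/2$ of it. This gives a $K$-fat model of $H$ in $Z$, a contradiction.

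We can thus apply Theorem~\ref{thm:main} to $G$ with fatness 5 (the result is trivial if $G$ has fewer than four vertices). Multiply the weights of $F$ by $(1+2\eps)K$, and treat each point of $Z$ like a nearest centre. Since $(1+\eps)(1+2\eps)\le1+5\eps$, the result follows after increasing $C_H$.
\end{proof}

\section{Conclusion and open problems}\label{sec:ccl}

The counterexamples of~\cite{DHIM,AD} show that the fat minor conjecture has to be weakened in some way. Theorem~\ref{thm:main} allows both an error depending on $n$ and a set of lost vertices, and we do not know whether both are needed.

\begin{qn}\label{qn:all}
Is every $n$-vertex graph with no $K$-fat $H$-minor quasi-isometric to an $H$-minor free graph, with constants at most $C_HK(\log n)^{O(1)}$?
\end{qn}

Our construction does not give this. When the spine of a comb with long teeth passes from one cell to another, the teeth attached near the boundary may be lost. A positive answer seems to require reattaching these teeth in a way that depends on the global structure of the graph.

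\begin{qn}
Does Theorem~\ref{thm:main}, without its last sentence, hold with $A$ depending only on $H$, $K$, $\eps$ and $\delta$?
\end{qn}

Finally, we know of no obstruction to a version of the conjecture in expectation with no dependence on $n$.

\begin{qn}
Let $H$ be 2-connected. Is every connected graph with no $K$-fat $H$-minor dominated by a random weighted $H$-minor free graph whose expected distortion is bounded in terms of $H$ and $K$?
\end{qn}

By Theorem~\ref{thm:random}, only pairs of vertices at polylogarithmic distance stand in the way.

\end{document}
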